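\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cvn}[theorem]{Convention}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\varepsilon}

\title{Rank rigidity for coarse median groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite finitely generated group with a coarse median of finite rank either contains a Morse element or is quasi-isometric to a product of two unbounded spaces. More precisely, it is quasi-isometric to a finite product of spaces that contain Morse rays. The median need not be invariant, so this is a splitting theorem for a class of groups closed under quasi-isometry. The class contains every group quasi-isometric to a finite-dimensional CAT(0) cube complex or to a hierarchically hyperbolic space, and every group acting properly and coboundedly on a geodesic median space of any rank. If the median is invariant, a group that does not split is virtually cyclic or acylindrically hyperbolic.

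The main new tool is a counting argument that finds arbitrarily large product balls without using a group action.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In non-positive curvature, the absence of hyperbolic directions tends to have a structural explanation. The model statement is the Rank Rigidity Theorem of Ballmann \cite{Bal} and Burns--Spatzier \cite{BS}: if the universal cover of a closed non-positively curved manifold has no periodic Morse geodesic, then it is a Riemannian product or a symmetric space of higher rank. Ballmann and Buyalo \cite{BB} conjectured an extension to CAT(0) spaces.

Caprace and Sageev \cite{CS} proved rank rigidity for CAT(0) cube complexes, where products are the only alternative to rank one. Fioravanti \cite{Fio} carried much of their machinery over to median spaces of finite rank. A coarse version holds for hierarchically hyperbolic groups, by work of Durham--Hagen--Sisto \cite{DHS} and Petyt--Spriano \cite{PS}. In all these results the group preserves a fine structure, made of walls or of projections, and the proofs rely on its dynamics on that structure.

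Under coarser hypotheses, attention has gone to \emph{weak rank rigidity}, the alternative between a Morse element and linear divergence. Behrstock and Dru\c{t}u \cite{BD} raised this question for CAT(0) spaces, and it was settled in \cite{KR,PSZ}. Recently Dru\c{t}u, Spriano and Zbinden \cite{DSZ} proved it for every group with an invariant, undirected, navigable path system. As they explain, linear divergence is a substitute for the structural half of rank rigidity, which their hypotheses are not expected to deliver.

This leaves open whether the structural half is a large-scale phenomenon at all. Is there a quasi-isometry invariant notion of non-positive curvature under which linear divergence forces a splitting? We show that Bowditch's coarse medians \cite{Bow13} are such a notion.

\subsection{Main theorem and applications}

We call a finitely generated group \emph{coarse median} if its Cayley graph has a coarse median of finite rank (Definition~\ref{def:cm}). As in \cite{Bow13}, no compatibility with the group action is required. The median is \emph{invariant} if it commutes with the action up to a uniformly bounded error.

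\begin{theorem}[Rank rigidity]\label{thm:main}
Let $G$ be an infinite coarse median group. Exactly one of the following holds.
\begin{enumerate}
\item $G$ contains a Morse element.
\item $G$ is quasi-isometric to a product of two unbounded coarse median graphs.
\end{enumerate}
If the median is invariant, then in the first case $G$ is virtually cyclic or acylindrically hyperbolic, and in the second case the quasi-isometry can be chosen to preserve medians up to bounded error.
\end{theorem}

The splitting can be continued until all factors have rank one, which gives a coarse analogue of the de Rham decomposition.

\begin{theorem}\label{thm:derham}
Let $G$ be an infinite finitely generated group with a coarse median of rank at most $\nu$. Then $G$ is quasi-isometric to a product $X_1\times\dots\times X_k$ of coarse median graphs, with $1\le k\le\nu$, such that every vertex of every $X_i$ is the origin of a uniformly Morse geodesic ray in $X_i$.
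\end{theorem}

Consequently, a single asymptotic cone detects whether the group splits.

\begin{corollary}\label{cor:equiv}
For an infinite coarse median group $G$ the following are equivalent: $G$ has linear divergence; some asymptotic cone of $G$ has no cut-point; $G$ contains no Morse ray; $G$ is quasi-isometric to a product of two unbounded geodesic spaces.
\end{corollary}

\begin{corollary}\label{cor:examples}
The results above apply to every infinite finitely generated group that
\begin{enumerate}
\item is quasi-isometric to a finite-dimensional CAT(0) cube complex, or
\item is quasi-isometric to a hierarchically hyperbolic space, or
\item acts metrically properly and coboundedly on a geodesic median space, of finite or infinite rank.
\end{enumerate}
In the last case the median is invariant.
\end{corollary}

In the first two cases the space need not have any isometries. In the third, weak rank rigidity was proved in \cite{DSZ}, and the splitting is what we add. To our knowledge, Theorem~\ref{thm:main} is new even for invariant medians.

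Theorem~\ref{thm:main} has no third case for symmetric spaces and buildings, in agreement with Haettel's theorem that higher rank lattices are not coarse median \cite{Hae}. For the same reason, our results do not cover all CAT(0) groups, and they do not settle the conjecture of \cite{BB}. The splitting is geometric and cannot be made algebraic, as the simple lattices of Burger and Mozes show \cite{BM}. Finally, for a non-invariant median we obtain a Morse element but do not prove acylindrical hyperbolicity. The latter does not follow formally from the former, even given the Morse local-to-global property \cite{AZ}.

\subsection{Shadows and the splitting alternative}

The flipping and skewering arguments of \cite{CS} are unavailable here: there are no walls, and the group does not preserve the median. Coarse medians on a given group are also far from unique \cite{Man}, and the given one may not split. For example, five quadrants glued cyclically form an irreducible cube complex quasi-isometric to $\mathbb Z^2$.

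We therefore look for arbitrarily large balls that are approximate products. Recentring at these balls gives, in the limit, a new median on the same Cayley graph, and that median splits.

Fix a root $o$. The \emph{shadow} of $x$ consists of the points $w$ such that $x$ lies coarsely between $o$ and $w$. We call a coarse median graph \emph{extendable} if shadows contain large balls, in a uniform way (Definition~\ref{def:ext}). A degree argument in the asymptotic cone shows that Cayley graphs are extendable (Proposition~\ref{prop:ext}). The core of the paper is the following statement, in which no group appears.

\begin{theorem}[{Theorem~\ref{thm:alt} and Proposition~\ref{prop:morse}}]
Let $X$ be an unbounded extendable coarse median graph. Then either some pointed limit of $X$ is quasi-isometric to a product of two unbounded extendable coarse median graphs, or every vertex of $X$ is the origin of a uniformly Morse ray.
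\end{theorem}

The proof studies the gate projection of a shadow to a convex set, which we call its \emph{trace}. Traces shrink as one moves away from the root. If they can always be made bounded, one obtains a Morse ray. Otherwise we choose a trace that is as thin as possible, in the sense of counting points in balls. Every smaller trace must then agree with it on some large ball, and a second count turns this into a product structure. Both counts use that the valence is bounded.

\subsection{Navigability}

To pass from rays to group elements we use the framework of \cite{DSZ}, where median spaces are shown to be navigable. We extend this to the coarse setting.

\begin{theorem}\label{thm:nav}
Every coarse median graph has an undirected navigable path system, and hence the Morse local-to-global property. If a group of graph automorphisms preserves the median up to a uniformly bounded error, the path system can be chosen invariant.
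\end{theorem}

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects the facts we use about coarse medians and constructs gates. Theorem~\ref{thm:nav} is proved in Section~\ref{sec:ladders}, and extendability in Section~\ref{sec:ext}. Section~\ref{sec:split} contains the splitting argument, and Section~\ref{sec:morse} constructs Morse rays. The main theorems are deduced in Section~\ref{sec:rr}, and Corollary~\ref{cor:examples} in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

Graphs are connected and, except when we discuss path systems, are identified with their vertex sets. Balls are closed. Products carry the $\ell^1$ metric.

\subsection{Coarse medians}

Recall that every median algebra embeds in a power of the median algebra $\{0,1\}$, and that its \emph{rank} is the supremum of the $n$ such that $\{0,1\}^n$ embeds in it. A median algebra generated by $p$ elements is finite, of size bounded in terms of $p$.

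\begin{definition}[\cite{Bow13}]\label{def:cm}
A map $\mu\colon X^3\to X$ on a metric space is a \emph{coarse median of rank at most $\nu$} if there are a constant $k_0$ and a function $h$ with the following properties.
\begin{enumerate}
\item[(C1)] $d(\mu(x,y,z),\mu(x',y',z'))\le k_0(d(x,x')+d(y,y')+d(z,z'))+h(0)$.
\item[(C2)] For every $A\subset X$ with $|A|\le p$ there are a finite median algebra $\Pi$ of rank at most $\nu$ and maps $\varphi\colon A\to\Pi$, $\lambda\colon\Pi\to X$, such that $\lambda$ preserves medians up to error $h(p)$ and $d(a,\lambda\varphi a)\le h(p)$ for all $a\in A$.
\end{enumerate}
A \emph{coarse median graph} is a graph of bounded valence with a coarse median of finite rank. A map is \emph{quasi-median} if it preserves medians up to bounded error.
\end{definition}

Coarse medians can be transported along quasi-isometries without changing the rank. Products are given the coordinatewise median.

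\begin{cvn}
From now on $(X,\mu)$ is a coarse median graph of rank at most $\nu$. The letter $C$ denotes a constant that may change from line to line. It depends only on $(X,\mu)$ and on constants already fixed, and never on the points or subsets under consideration. We write $x\approx y$ for $d(x,y)\le C$, and say that $u$ is \emph{between} $x$ and $y$ if $u\approx\mu(x,u,y)$.
\end{cvn}

For $A\subset X$ let $J(A)=A\cup\{\mu(a,a',x): a,a'\in A,\ x\in X\}$. The \emph{hull} of $A$ is the $\nu$-fold iterate $H(A)=J^\nu(A)$. We need the following results of Bowditch; see \cite[\S\S2, 6, 7]{Bow13}, \cite{Bow16} and \cite[\S6]{Bow18}.

\begin{theorem}\label{thm:bow}
\leavevmode
\begin{enumerate}
\item In a median algebra of rank at most $\nu$, the convex hull of $A$ is $J^\nu(A)$.
\item An asymptotic cone of $X$, with the limit of $\mu$, is a median algebra of some rank $n\le\nu$. Its metric is bi-Lipschitz equivalent to a complete connected median metric that induces this median.
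\item Compact subsets of such a cone have covering dimension at most $n$, and the cone contains a topologically embedded $n$-ball.
\end{enumerate}
\end{theorem}

\subsection{Truth tables}

Most of our estimates come from the following principle, versions of which appear in \cite{Zei,NWZ}.

\begin{lemma}\label{lem:table}
Let $s,t,s_1,t_1,\dots,s_m,t_m$ be median terms in finitely many variables. Suppose that every assignment of values in $\{0,1\}$ satisfying $s_i=t_i$ for all $i$ also satisfies $s=t$. Then for every assignment of values in $X$,
\[
d(s,t)\le C\Big(1+\sum_i d(s_i,t_i)\Big).
\]
\end{lemma}

\begin{proof}
Consider the median algebra generated by the variables subject to the relations $s_i=t_i$. It embeds in a power of $\{0,1\}$, so $s=t$ holds in it. Hence $s$ can be transformed into $t$ by finitely many replacements of a subterm, each using an axiom of median algebras or one of the relations. The axioms hold in $X$ up to a constant, by (C1) and (C2). By (C1), the error made in a subterm changes the whole term by at most a linear function of that error.
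\end{proof}

We refer to an application of Lemma~\ref{lem:table} as a \emph{truth table}. For instance, $H(B(x,r))\subset B(x,C(r+1))$ by a truth table, since a point of a hull is given by a term of bounded depth.

\begin{lemma}\label{lem:between}
If $0\le s\le d(x,y)$, there is $u$ between $x$ and $y$ with $s\le d(x,u)\le s+C$.
\end{lemma}

\begin{proof}
Apply $\mu(x,y,\cdot)$ to the vertices of a geodesic from $x$ to $y$, and add $x$ and $y$ at the two ends. This gives a sequence of points between $x$ and $y$ with steps at most $C$. Take the first one at distance at least $s$ from $x$.
\end{proof}

\subsection{Monotone sequences and gates}

A sequence $(y_i)$, or a path, is \emph{$a$-monotone} if $d(y_j,\mu(y_i,y_j,y_l))\le a$ whenever $i\le j\le l$.

\begin{lemma}\label{lem:variation}
For every $\eps>0$ there is $N$ such that, for every $a$ and all sufficiently large $R$, no $a$-monotone sequence $y_0,\dots,y_N$ of diameter at most $R$ has all its steps of length at least $\eps R$.
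\end{lemma}

\begin{proof}
Otherwise, for each $N$ there is such a sequence with constants $a_N$ and $R_N\ge N(a_N+1)$. In an asymptotic cone with scaling sequence $(R_N)$ we obtain a bounded infinite $0$-monotone sequence with steps at least $\eps$. This contradicts Theorem~\ref{thm:bow}(2), because a median metric is additive along a monotone sequence.
\end{proof}

Coarse gates are studied in \cite{BowH}, and a related construction appears in \cite{SW}. We include a proof of the uniform statement that we need.

\begin{lemma}\label{lem:gate}
Let $Q$ be the hull of a non-empty set. There is a map $\pi\colon X\to Q$, called a \emph{gate}, such that $\pi z\approx\mu(z,\pi z,q)$ for all $z\in X$ and $q\in Q$. The constant does not depend on $Q$.
\end{lemma}

\begin{proof}
Write $Q=H(A)$. A point of $J(Q)$ is given by a term of bounded depth in points of $A$ and of $X$. Apply (C2) to these points, use Theorem~\ref{thm:bow}(1) in $\Pi$, and return to $X$ by $\lambda$. This shows that $J(Q)$ lies in the $C$-neighbourhood of $Q$.

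Fix $z$. For $q\in Q$ let $D(q)=\max_{q'\in Q}d(q,\mu(z,q,q'))$, an integer that is at most $C(d(z,q)+1)$. Choose $q_0\in Q$ with $D=D(q_0)$ minimal. It suffices to bound $D$, as we can then put $\pi z=q_0$.

Let $N$ be given by Lemma~\ref{lem:variation} for $\eps=1/6$. Given $q_i$, choose $q_i'$ realising $D(q_i)\geq D$, and then $q_{i+1}\in Q$ with $q_{i+1}\approx\mu(z,q_i,q_i')$. Thus $d(q_i,q_{i+1})\ge D-C$. By a truth table there is a constant $a$ such that $q_0,\dots,q_N$ is $a$-monotone and $d(q_j,\mu(z,q_0,q_j))\le a$ for $j\le N$. Hence $d(q_0,q_j)\le D+a$. If $D$ is large, the sequence has diameter at most $3D$ and steps at least $D/2$, contrary to the choice of $N$.
\end{proof}

\begin{remark}[Truth tables with a gate]\label{rem:gate}
Fix $o\in Q$. Lemma~\ref{lem:table} extends to terms involving $\pi$. Treat the finitely many points $\pi z$ that occur as new variables, and add the hypotheses $\pi z=\mu(z,\pi z,q)$, where $q$ ranges over $o$ and the new variables. In $\{0,1\}$ we may assume that $o=0$. The hypotheses then leave two possibilities: either $\pi z=z$ for all $z$ involved, or $\pi z=0$ for all $z$ involved. We call these the \emph{tangent} and the \emph{normal} case. In a cube complex they correspond to hyperplanes that do and do not cross $Q$.

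An implication valid in both cases therefore holds in $X$ with linear error, uniformly in $Q$ and $o$. For example, $\pi$ is uniformly coarsely Lipschitz and quasi-median. Note also that $\pi q\approx q$ for $q\in Q$.
\end{remark}

\subsection{Morse properties and path systems}

A quasi-geodesic is \emph{Morse} if quasi-geodesics with endpoints on it stay within a distance of it that depends only on their constants. The function giving this distance is its \emph{gauge}. An element of infinite order is Morse if it generates a Morse quasi-geodesic. We use the following standard criterion; see \cite[\S6]{MM} and \cite[\S2]{ABD}.

\begin{lemma}\label{lem:contr}
Let $\gamma$ be a quasi-geodesic in a graph $X$, and let $\tau\colon X\to\gamma$ be a coarsely Lipschitz map that moves points of $\gamma$ a bounded distance. Suppose that $d(\tau p,\tau w)\le C$ whenever $d(p,w)\le d(w,\gamma)/C-C$. Then $\gamma$ is Morse, with gauge depending only on the constants involved.
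\end{lemma}

We also use two facts from \cite{DMS}. A finitely generated group has linear divergence if and only if none of its asymptotic cones has a cut-point. If it contains a Morse ray, then all its asymptotic cones have cut-points.

A \emph{path system} on a geodesic space is a family of uniform quasi-geodesic segments, called \emph{special paths}, that is closed under taking subpaths and joins every pair of points. It is \emph{undirected} if it is closed under reversal. Following \cite[\S3.3]{DSZ}, it is \emph{navigable} if there are $\Lambda$ and $k$ with the following property. Let $R\ge\Lambda$, and let $\alpha$ be a concatenation of $n$ special paths with $d(m,\alpha)\ge R$ and with endpoints in $B(m,2R)$. Then these endpoints are joined by a concatenation of at most $kn$ special paths that has length at most $\Lambda nR$ and avoids $B(m,R/\Lambda)$.

The Morse local-to-global property was introduced in \cite{RST}. We only need the following consequence of it: for each gauge $M$ there is $L$ such that a path whose subpaths of length at most $L$ are $M$-Morse geodesics is a Morse quasi-geodesic.

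\begin{theorem}[{\cite[Corollary 4.3 and Theorem 1.1]{DSZ}}]\label{thm:dsz}
A geodesic space with an undirected navigable path system has the Morse local-to-global property. If a group $G$ acts properly and coboundedly on the space, preserving the path system, then $G$ is virtually cyclic, has linear divergence, or is acylindrically hyperbolic.
\end{theorem}

\section{Ladders and navigability}\label{sec:ladders}

In this section we order $X$ by means of a root, and show how to iterate that order without accumulating errors. As a first application we prove Theorem~\ref{thm:nav}.

\subsection{The order defined by a root}

Given a \emph{root} $o\in X$, put
\[
x\wedge y=\mu(o,x,y),\qquad x\le_a y\iff d(x,x\wedge y)\le a .
\]
We write $x\le_a S$ if $x\le_a y$ for all $y\in S$. In $\{0,1\}$ with $o=0$, these are the usual meet and order. By truth tables we can fix a constant $c\ge1$, independent of the root, such that
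\begin{gather}
d(x,x\wedge y)\le c(d(x,y)+1),\qquad d(x\wedge y,x\wedge y')\le c(d(y,y')+1),\label{eq:lip}\\
x\le_a y\wedge w\ \Longrightarrow\ x\le_{c(a+1)}w,\label{eq:meet}\\
x\le_a y\le_{b} z\ \Longrightarrow\ x\le_{c(a+b+1)}z.\label{eq:trans}
\end{gather}
Similarly, $x\le_a y\le_b x$ implies $d(x,y)\le C(a+b+1)$.

Repeated use of \eqref{eq:trans} loses control of the error. The remedy is to compare points with balls. A sequence $(x_i)$ is an \emph{$(a,\ell)$-ladder} if $x_i\le_a B(x_{i+1},\ell)$ for all $i$. The normal cube paths of Niblo and Reeves \cite{NR} are the model.

\begin{lemma}\label{lem:ladder}
Let $a\geq0$ and $a'=c(a+1)$.
\begin{enumerate}
\item If $x\le_a B(y,\ell)$ and $y\le_\ell w$, then $x\le_{a'}w$.
\item If $(x_i)$ is an $(a,\ell)$-ladder with $\ell\ge a'+2c$, then $x_i\le_{a'}B(x_j,j-i)$ for all $i<j$.
\item There is $D=D(a)$ such that, in this situation, $d(x_i,x_j)\ge j-i-D$ whenever $i<j$ and $d(o,x_i)\ge D$.
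\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $y\wedge w\in B(y,\ell)$, so \eqref{eq:meet} applies.

(2) We induct on $j-i$, the case $j-i=1$ being clear. Let $w\in B(x_j,j-i)$, and choose $w_0\in B(x_j,j-i-1)$ with $d(w,w_0)\le1$. By induction $x_{i+1}\le_{a'}w_0$, so $x_{i+1}\le_{a'+2c}w$ by \eqref{eq:lip}. Now apply (1).

(3) If $d(o,x_i)\ge s$, Lemma~\ref{lem:between} gives $u$ between $x_i$ and $o$ with $s\le d(x_i,u)\le s+C$. Since $x_i\wedge u\approx u$, the relation $x_i\le_{a'}u$ fails once $s$ is large in terms of $a$. By (2) we then have $d(u,x_j)>j-i$. Take $D=s+C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nav}}

We first join any two vertices $o,y$ by a uniformly monotone uniform quasi-geodesic. Use $o$ as the root. Let $a$ be the constant of Lemma~\ref{lem:gate}, and let $\ell=a'+2c$. Put $y_0=y$, and let $y_{-i-1}$ be the image of $o$ under the gate to $H(B(y_{-i},\ell))$. This defines an $(a,\ell)$-ladder with bounded steps.

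By Lemma~\ref{lem:ladder}(2), we have $y_{-i}\le_{a'}o$ as soon as $i>d(o,y)$, and then $y_{-i}\approx o$. After enlarging $D$, we can therefore stop at the first term within distance $D$ of $o$, and add $o$ to the sequence. The result is uniformly monotone by Lemma~\ref{lem:ladder}(2) and a truth table, and it is a uniform quasi-geodesic by Lemma~\ref{lem:ladder}(3).

Join consecutive terms by geodesics and parametrise by arc length. Add partial edges to reach endpoints that are not vertices. Let $\mathcal P$ consist of all subpaths of these paths and their reverses. In the presence of a group as in the statement, include all translates. Then $\mathcal P$ is an undirected path system whose paths are uniformly monotone.

We now prove navigability. Let $m,R,\alpha,n$ be as in the definition, with $R$ large. Up to bounded errors we may work with vertices. Take $o=m$, and let $\pi$ be the gate to $Q=H(B(m,3R))$. Then $\diam Q\le CR$, and $\pi$ moves the endpoints of $\alpha$ a bounded distance.

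For $z\in\alpha$, Lemma~\ref{lem:between} gives $u\in B(m,3R)$ between $m$ and $z$ with $d(m,u)\ge R-C$. In both the tangent and the normal case, the relations $u=\pi u$, $u\le z$ and $\pi z=o$ imply $u=o$. Hence $d(m,u)\le C(d(m,\pi z)+1)$. So there is a constant $C_0$ such that $\pi(\alpha)$ avoids $B(m,R/C_0)$.

Fix $\eps>0$ so small that, for large $R$, a special path whose endpoints are at distance at most $2\eps R$ has length at most $R/2C_0$. The image under $\pi$ of each of the $n$ sides of $\alpha$ is a uniformly monotone sequence in $Q$ with bounded steps. Subdivide it by repeatedly passing to the first term at distance at least $\eps R$ from the current one. By Lemma~\ref{lem:variation}, this produces a bounded number of steps, each of length at most $2\eps R$.

Join consecutive subdivision points by special paths, and join the endpoints of $\alpha$ to their images. The resulting concatenation has at most $Cn$ sides and length at most $CnR$, and it avoids $B(m,R/2C_0)$. Thus $\mathcal P$ is navigable, and Theorem~\ref{thm:dsz} gives the Morse local-to-global property.\qed

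\section{Extendability}\label{sec:ext}

Our splitting argument requires that one can always move away from the root, in a strong sense.

\begin{definition}\label{def:ext}
The coarse median graph $X$ is \emph{extendable} if there is $K$ with the following property. For every root $o$, every $x$ and every $r\ge0$, there is $z$ with
\[
d(x,z)\le K(r+1)\quad\text{and}\quad x\le_K B(z,r).
\]
\end{definition}

This is an analogue of the almost geodesic completeness of cocompact CAT(0) spaces \cite{GO}. The proof below uses the stability of top-dimensional discs in asymptotic cones, in the spirit of \cite{KL}. Automorphisms of the graph are not assumed to respect the median.

\begin{proposition}\label{prop:ext}
An unbounded vertex-transitive coarse median graph is extendable.
\end{proposition}

\begin{proof}
Fix a non-principal ultrafilter $\omega$ and the scaling sequence $(m)_{m\in\mathbb N}$. As a metric space, the resulting asymptotic cone $Y$ is homogeneous and independent of the base points. By Theorem~\ref{thm:bow}(3) there is $n\ge1$ such that compact subsets of $Y$ have dimension at most $n$, and there is an embedding $f\colon\mathbb D\to Y$ of the closed unit ball of $\mathbb R^n$. We may assume that $p=f(0)$ is the base point.

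\begin{claim}\label{cl:degree}
If $F\colon\mathbb D\times[0,1]\to Y$ is a homotopy starting at $f$, and $F(\partial\mathbb D\times[0,1])$ misses $p$, then $p\in F(\mathbb D\times\{1\})$.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl:degree}.}
Otherwise the compact set $E=F(\partial\mathbb D\times[0,1])\cup F(\mathbb D\times\{1\})$ misses $f(\mathbb D')$ for some small ball $\mathbb D'$ around $0$. Map $f(\mathbb D)\cup E$ to the sphere $S^n=\mathbb D'/\partial\mathbb D'$ by collapsing everything outside the interior of $f(\mathbb D')$. The image of $F$ is compact and has dimension at most $n$, so this map extends over it \cite[Theorem VI.4]{HW}. Composing the extension with $F$ gives a homotopy, relative to $\partial\mathbb D$, from a map of degree one to a constant map. This is impossible.\hfill$\blacksquare$

\smallskip
Now take arbitrary sequences of base points $x_m$ and roots $o_m$, and identify the cone based at $(x_m)$ with $(Y,p)$. By \eqref{eq:lip}, the operations $\mu(o_m,\cdot,\cdot)$ induce an operation $\wedge$ on $Y$, even if the roots escape to infinity. It is idempotent, commutative, associative, and $k_0$-Lipschitz in each variable. Write $y\le w$ if $y\wedge w=y$.

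\begin{claim}\label{cl:ball}
There is $\eps>0$, independent of $(x_m)$ and $(o_m)$, such that $p\le B(f(u),\eps)$ for some $u\in\mathbb D$.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl:ball}.}
Suppose that for each $u$ there is $w_u\in B(f(u),\eps)$ with $p\not\le w_u$. Choose a finite open cover $(V_i)$ of $\mathbb D$, of multiplicity at most $n+1$, such that $f$ maps the convex hull of each $V_i$ to a set of diameter at most $\eps$. Choose points $u_i\in V_i$, and continuous functions $\phi_i\colon\mathbb D\to[0,1]$ with support in $V_i$ and $\max_i\phi_i=1$.

For $u\in V_i$, let $\gamma_i(u,\cdot)\colon[0,1]\to Y$ first follow the $f$-image of the segment $[u,u_i]$ and then a fixed geodesic from $f(u_i)$ to $w_{u_i}$. This path depends continuously on $u$ and stays within $2\eps$ of $f(u)$. Put $\gamma_i(u,0)=f(u)$ for $u\notin V_i$, and define a homotopy starting at $f$ by
\[
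F(u,t)=\bigwedge_i\gamma_i(u,t\phi_i(u)).
\]
At most $n+1$ terms of this meet differ from $f(u)$. Hence $d(F(u,t),f(u))\le C\eps$, with $C$ depending only on $n$ and $k_0$. Choose $\eps$ with $C\eps<d(p,f(\partial\mathbb D))$. By Claim~\ref{cl:degree}, $F(u,1)=p$ for some $u$. But $\phi_i(u)=1$ for some $i$, so $p=F(u,1)\le w_{u_i}$, a contradiction.\hfill$\blacksquare$

\smallskip
Let $\Lambda=\diam f(\mathbb D)+1$. For $\omega$-almost every $m$, the following holds with $\ell=\eps m$: for every root $o$ and every $x$ there is $z$ such that
\begin{equation}\label{eq:step}
d(x,z)\le\Lambda m\quad\text{and}\quad x\le_{\ell/2c}B(z,\ell).
\end{equation}
Indeed, otherwise choose counterexamples $(o_m,x_m)$, and let $(z_m)$ represent the point $f(u)$ given by Claim~\ref{cl:ball}. For $\omega$-almost every $m$ there is $w_m\in B(z_m,\eps m)$ with $d(x_m,x_m\wedge w_m)>\eps m/2c$. The limit of $(w_m)$ contradicts the claim.

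Fix such an $m$ with $\ell\ge6c$. Starting from any $x$ and iterating \eqref{eq:step}, we obtain an $(a,\ell)$-ladder $x=y_0,y_1,\dots$ with $a=\ell/2c$. Here $a'=\ell/2+c$, so $\ell\ge a'+2c$. Lemma~\ref{lem:ladder}(2) gives $x\le_{a'}B(y_j,j)$ for all $j\geq 1$, while $d(x,y_j)\le\Lambda mj$.
\end{proof}

\section{The splitting alternative}\label{sec:split}

\textbf{Setup.} In this section and the next, $X$ is extendable with constant $K$, and $\kappa=c(K+1)$. Given a root, the \emph{shadow} of $x$ is
\[
U(x)=\{w: x\le_\kappa w\},
\]
and we write $x\preceq z$ if $U(z)\subset U(x)$. Note that $x\in U(x)$, and that $\preceq$ is transitive, with no error.

A \emph{frame} consists of a root $o$, a hull $Q$ containing $o$, and a gate $\pi\colon X\to Q$. Given a frame, the \emph{trace} of $x$ is $T(x)=\pi(U(x))$. Thus $x\preceq z$ implies $T(z)\subset T(x)$.

\begin{definition}
We say that $X$ has \emph{bounded traces} if there is $L$ with the following property. For every frame and every $y$ with $U(y)\cap Q=\emptyset$, there is $z\succeq y$ with $d(y,z)\le L$ and $\diam T(z)\le L$.
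\end{definition}

A \emph{limit} of $X$ is a pointed limit of $(X,\mu,e_r)$, for a sequence of vertices $e_r$, without rescaling. Every sequence has a convergent subsequence, since the valence is bounded and $d(x,\mu(x,y,z))\le C(d(x,y)+1)$.

A limit is again an extendable coarse median graph of rank at most $\nu$. Indeed, (C1) and extendability involve only bounded regions. So does (C2), once $\Pi$ is replaced by the subalgebra generated by $\varphi(A)$.

We say that a coarse median graph \emph{splits} if it has a quasi-median quasi-isometry to a product of two unbounded extendable coarse median graphs.

\begin{theorem}\label{thm:alt}
Either $X$ has bounded traces, or some limit of $X$ splits.
\end{theorem}

For the rest of the section we assume that $X$ does not have bounded traces.

\subsection{Thin traces}

A \emph{framed point} is a vertex $b$ together with a frame such that $U(b)\cap Q=\emptyset$. Any $z\succeq b$ is then a framed point for the same frame. Call $b$ \emph{$n$-persistent} if $\diam T(z)>n$ for all $z\succeq b$ with $d(b,z)\le n$. By assumption, $n$-persistent points exist for every $n$. For positive integers $\rho$ and $n$ put
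\[
m(b;\rho,n)=\max\{\,|T(b)\cap B(w,\rho)| : w\in T(b),\ d(w,\pi b)\le n\,\}.
\]
Given a sequence $\mathbf m=(m_\rho)_{\rho\ge1}$ of non-negative integers, we say that $b$ is \emph{$n$-thin for $\mathbf m$} if it is $n$-persistent and $m(b;\rho,n)\le m_\rho$ for all $\rho\le n$. The sequence $\mathbf m$ is \emph{attained} if such a framed point exists for every $n$.

The sequence of maximal cardinalities of $\rho$-balls is attained. The attained sequences that it dominates form a closed subset of a product of finite sets, because $n$-thinness involves only finitely many terms. Hence there is a lexicographically least one. We fix this sequence $\mathbf m$, and use the word \emph{thin} with respect to it.

\begin{lemma}\label{lem:thin}
There is a function $\sigma$ with the following property. Given $\rho$ and $s$, let $n$ be large enough. If $b$ is $n$-thin, $z\succeq b$ and $d(b,z)\le s$, then there is $w\in T(z)$ such that
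\[
d(w,\pi z)\le\sigma(\rho)\quad\text{and}\quad T(b)\cap B(w,\rho)\subset T(z).
\]
\end{lemma}

\begin{proof}
Lowering $m_\rho$ by one gives a sequence that is not attained. So there is $\sigma=\sigma(\rho)\ge\rho$ such that every $\sigma$-thin point $z$ has $m(z;\rho,\sigma)=m_\rho$.

Let $b$ and $z$ be as in the statement. We have $T(z)\subset T(b)$ and $d(\pi b,\pi z)\le C(s+1)$. Hence $z$ is $\sigma$-thin provided that $n\ge\sigma+s+C(s+1)$. There is therefore $w\in T(z)$ with $d(w,\pi z)\le\sigma$ and
\[
|T(z)\cap B(w,\rho)|=m_\rho\ge m(b;\rho,n)\ge|T(b)\cap B(w,\rho)|.
\]
Since $T(z)\subset T(b)$, the two intersections are equal.
\end{proof}

\subsection{Product balls}

Given a frame, we measure distance in the directions normal to $Q$ by
\[
\delta(z,v)=d\big(v,\mu(z,v,\pi v)\big)+d\big(z,\mu(v,z,\pi z)\big).
\]
In $\{0,1\}$, the equation $\delta(z,v)=0$ always holds in the tangent case, and means $z=v$ in the normal case. The equation $\pi z=\pi v$ behaves in the opposite way. By Remark~\ref{rem:gate},
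\begin{equation}\label{eq:delta}
\begin{gathered}
d(z,v)\le C\big(\delta(z,v)+d(\pi z,\pi v)+1\big),\\
\delta(z,v)\le C(d(z,v)+1),\qquad \delta(z,v)\le C\big(\delta(z,u)+\delta(u,v)+1\big).
\end{gathered}
\end{equation}

A point can be transported parallel to $Q$ to any position in its trace. For $w\in T(z)$, choose $p\in U(z)$ with $\pi p=w$ and put $z^w=\mu(z,\pi p,p)$. In $\{0,1\}$ we have $z\le p$, so $z^w$ equals $p$ in the tangent case and $z$ in the normal case. Hence there is a constant $C_1$ such that
\begin{equation}\label{eq:transport}
\delta(z,z^w)\le C_1,\qquad d(\pi(z^w),w)\le C_1,\qquad z\le_{C_1}z^w.
\end{equation}

The next proposition provides balls in which the normal coordinate of any point can be combined with the tangent coordinate of any other. The essential point is that the constant does not depend on the radius.

\begin{proposition}\label{prop:balls}
There is a constant $C_*$ such that for every $r$ there are a frame and a vertex $e$ with the following properties.
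\begin{enumerate}
\item For all $z,z'\in B(e,r)$ there is $v$ with $\delta(z,v)\le C_*$ and $d(\pi v,\pi z')\le C_*$.
\item $B(e,r)\cap Q=\emptyset$ and $\diam T(e)>r$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Constants independent of $r$.} Let $C_2=c(C_1+K+1)$ and $\ell=c(C_2+\kappa+1)$. By \eqref{eq:delta}, choose $C_3$ such that $\delta(z,v)\le C_1$ and $\delta(z',v)\le C_1$ imply $\delta(z,z')\le C_3$.

\smallskip
\textbf{The base point.} Let $b$ be $n$-thin, where $n$ will be chosen in terms of $r$. By extendability, there is $b'$ with $d(b,b')\le K(\ell+1)$ and $b\le_K B(b',\ell)$. Let
\[
Z=\{z: b'\le_{C_2}z\},
\]
a set that contains $b'$. Every $z\in Z$ satisfies $b\preceq z$. Indeed, if $w\in U(z)$, then $b'\le_\ell w$ by \eqref{eq:trans}, and so $w\in U(b)$ by Lemma~\ref{lem:ladder}(1).

For each $w\in T(b')$, extendability gives a vertex $e(w)$ within $K(r+1)$ of $(b')^w$ such that $(b')^w\le_K B(e(w),r)$. By \eqref{eq:transport} and \eqref{eq:trans}, $B(e(w),r)\subset Z$.

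\smallskip
\textbf{Constants depending on $r$.} By \eqref{eq:delta} and \eqref{eq:transport}, there is an integer $R=R(r)$ such that $\delta(b',b')\le R$ and
\begin{equation}\label{eq:R}
\delta(b',z)\le R,\quad d(\pi z,w)\le R\qquad\text{for all } w\in T(b'),\ z\in B(e(w),r).
\end{equation}
For any $w$, consider the points $z^w$ with $\delta(b',z)\le R$ and $w\in T(z)$. By \eqref{eq:delta} and \eqref{eq:transport}, they form a set whose diameter is bounded in terms of $R$. Hence there are at most $N=N(r)$ of them. Define radii by
\[
\rho_N=R,\qquad \rho_{t-1}=R+\sigma(\rho_t)+\rho_t\quad(1\le t\le N).
\]
By \eqref{eq:delta}, there is $s=s(r)$ such that $d(b,z)\le s$ whenever
\begin{equation}\label{eq:range}
\delta(b',z)\le R\quad\text{and}\quad d(\pi z,\pi b')\le\sigma(\rho_0)+\rho_0+R.
\end{equation}
None of $R,N,\rho_t,s$ depends on $n$ or on $b$. We can thus choose $n\ge\max\{r,s\}$ so large that Lemma~\ref{lem:thin} applies to $s$ and to each of $\rho_0,\dots,\rho_N$.

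\smallskip
\textbf{The induction.} We construct points $z_t\in Z$ and $w_t\in T(z_t)$, for $t=0,1,\dots$ and $t\le N$, such that:
\begin{enumerate}
\item[(a)] $\delta(b',z_t)\le R$, and $\delta(z_j,z_t)>C_3$ for $j<t$;
\item[(b)] $T(b)\cap B(w_t,\rho_t)\subset T(z_t)$;
\item[(c)] $B(w_t,\rho_t)\subset B(w_{t-1},\rho_{t-1})$ if $t\geq1$.
\end{enumerate}
Let $z_0=b'$, and let $w_0$ be given by Lemma~\ref{lem:thin} for $z_0$ and $\rho_0$. In particular $d(w_0,\pi b')\le\sigma(\rho_0)$.

Suppose that stage $t$ has been completed. By (b) and (c),
\begin{equation}\label{eq:all}
T(b)\cap B(w_t,\rho_t)\subset T(z_j)\qquad\text{for all } j\le t.
\end{equation}
As $w_t\in T(z_t)\subset T(b)$, it follows that $w_t\in T(z_j)$ for all $j\le t$. The $t+1$ points $z_j^{w_t}$ are therefore defined, and they are pairwise distinct by (a) and the choice of $C_3$. Hence $t<N$.

Since $w_t\in T(z_0)=T(b')$, the vertex $e=e(w_t)$ is defined. Every point of $B(e,r)$ satisfies \eqref{eq:range}, by \eqref{eq:R} and (c), and so lies within distance $s$ of $b$.

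If every $z\in B(e,r)$ has $\delta(z_j,z)\le C_3$ for some $j\le t$, we stop. Otherwise choose $z_{t+1}\in B(e,r)$ for which this fails, and let $w_{t+1}$ be given by Lemma~\ref{lem:thin} for $z_{t+1}$ and $\rho_{t+1}$. Then (a) and (b) hold at stage $t+1$. So does (c), because $d(w_{t+1},w_t)\le\sigma(\rho_{t+1})+R$.

\smallskip
\textbf{Conclusion.} Since stage $N$ cannot be completed, the construction stops at some stage $t$. Let $e=e(w_t)$ and $z,z'\in B(e,r)$, and choose $j\le t$ with $\delta(z_j,z)\le C_3$. We have $\pi z'\in T(z')\subset T(b)$ and $d(\pi z',w_t)\le R\le\rho_t$. Hence $\pi z'\in T(z_j)$ by \eqref{eq:all}. By \eqref{eq:delta} and \eqref{eq:transport}, the point $v=z_j^{\pi z'}$ satisfies (1), with $C_*$ depending only on $C_1$, $C_3$ and the constant in \eqref{eq:delta}.

For (2), note that $B(e,r)\subset Z\subset U(b)$, which is disjoint from $Q$. Moreover $e\succeq b$ and $d(b,e)\le s\le n$, so $\diam T(e)>n\ge r$ by persistence.
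\end{proof}

\subsection{Proof of Theorem~\ref{thm:alt}}

For each $r$, take a frame and a vertex $e=e_r$ as in Proposition~\ref{prop:balls}. For $z,z'\in B(e,r)$, let $z*z'$ be a point $v$ as in (1). In $\{0,1\}$, the point $z*z'$ equals $z'$ in the tangent case and $z$ in the normal case. Remark~\ref{rem:gate} therefore gives the following, with constants independent of $r$, whenever the terms are defined:
\begin{equation}\label{eq:star}
\begin{gathered}
d(x*x',y*y')\le C\big(d(x,y)+d(x',y')+1\big),\\
x*x\approx x,\qquad (x*y)*(z*w)\approx x*w,\\
\mu(x*x',y*y',z*z')\approx\mu(x,y,z)*\mu(x',y',z').
\end{gathered}
\end{equation}

Fix $s$, and let $r$ be large compared with $s$. Since $d(e,\pi e)>r$, Lemma~\ref{lem:between} gives $u$ between $e$ and $\pi e$ with $s\le d(e,u)\le s+C$. In the tangent case $u=e$, so a truth table gives $u*e\approx u$.

Next, as $\diam T(e)>r$, there is $w\in T(e)$ with $d(w,\pi e)>r/2$, and then $d(e,e^w)\ge r/C-C$. Choose $u'$ between $e$ and $e^w$ with $s\le d(e,u')\le s+C$. In the normal case $u'=e$, so $e*u'\approx u'$.

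Pass to a subsequence along which $(X,\mu,*,e_r)$ converges to $(X',\mu,*,e)$. The operation $*$ is now defined everywhere and satisfies \eqref{eq:star}. Put
\[
\alpha(x)=x*e,\qquad\beta(x)=e*x,\qquad A=\alpha(X'),\qquad B=\beta(X').
\]
The points $u$ and $u'$ show that $A$ and $B$ are unbounded. By \eqref{eq:star}, the maps $\alpha$ and $\beta$ are coarsely Lipschitz, quasi-median, and coarsely idempotent. Also by \eqref{eq:star}, the maps $x\mapsto(\alpha x,\beta x)$ and $(a,b)\mapsto a*b$ are coarsely Lipschitz and coarsely inverse to each other. So they are quasi-isometries between $X'$ and $A\times B$.

It remains to give the factors the required structure, and by symmetry we only treat $A$. Applying $\alpha$ to geodesics shows that a bounded neighbourhood of $A$ spans a connected, undistorted subgraph of $X'$. We replace $A$ by this subgraph and give it the median $\alpha\circ\mu$. Property (C1) is clear, and (C2) follows by composing $\lambda$ with $\alpha$. With these medians, $(\alpha,\beta)$ is quasi-median.

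Finally, let $o,x\in A$ and $r\ge0$. Since $X'$ is extendable, there is $z$ with $x\le_K B(z,r')$ and $d(x,z)\le K(r'+1)$, where $r'$ is a large multiple of $r+1$. If $a\in A$ is within distance $r$ of $\alpha z$, then $a*z$ is within $C(r+1)$ of $\alpha z*z\approx z$. Hence $x\le_K a*z$. Applying $\alpha$, and using $\alpha(a*z)\approx a$, we get $x\le_C a$ in $A$. Since $d(x,\alpha z)\le C(r+1)$, the graph $A$ is extendable. Thus $X'$ splits.\qed

\section{Bounded traces and Morse rays}\label{sec:morse}

We now treat the other side of the alternative. The next lemma plays the part of the strongly separated hyperplanes of \cite{CS}.

\begin{lemma}\label{lem:neck}
Suppose that $X$ has bounded traces. There are $K_1$ and $L_1$ such that, for every root and every $x$, there is $z\succeq x$ with $d(x,z)\le L_1$ and
\[
d(p\wedge w,z\wedge w)\le L_1\qquad\text{whenever } p\in U(z)\text{ and } x\not\le_{K_1}w .
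\]
\end{lemma}

\begin{proof}
If $x\not\le_{K_1}w$, Lemma~\ref{lem:between} gives a point $u$ between $x$ and $x\wedge w$ with
\begin{equation}\label{eq:u}
K_1\le d(x,u)\le K_1+C_4,\qquad u\le_{C_4}x,
\end{equation}
and with $x\wedge w\le_{C_4}u$. Here $C_4$ is a constant independent of $K_1$.

For each $u$ satisfying \eqref{eq:u}, let $Q_u$ be the hull of $\{o\}\cup\{w: x\wedge w\le_{C_4}u\}$, with gate $\pi_u$. In $\{0,1\}$, the condition $x\wedge w\le u$ passes to a median as soon as two of the three arguments satisfy it. Hence $x\wedge q\le_C u$ for all $q\in Q_u$. If such a $q$ were in $U(x)$, we would get $x\le_C u$, and therefore $d(x,u)\le C$. These constants do not depend on $K_1$. We can thus fix $K_1$ so large that $U(x)\cap Q_u=\emptyset$ for all $u$.

The number of points $u$ is uniformly bounded. Apply the definition of bounded traces to the sets $Q_u$ in turn, each time starting from the point obtained at the previous step. As the shadows are nested, we obtain $z\succeq x$, at uniformly bounded distance from $x$, such that $\diam\pi_u(U(z))\le L$ for all $u$.

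If $x\not\le_{K_1}w$, then $w\in Q_u$ for some $u$. Since $w\approx\pi_uw$, a truth table gives $p\wedge w\approx\pi_up\wedge w$ for all $p$. For $p\in U(z)$ we conclude that
\[
p\wedge w\approx\pi_up\wedge w\approx\pi_uz\wedge w\approx z\wedge w.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:morse}
If $X$ is unbounded and has bounded traces, then every vertex is the origin of a uniformly Morse geodesic ray.
\end{proposition}

\begin{proof}
Let $x_0\in X$. Put $\kappa'=c(\kappa+1)$ and $\ell=\max\{K_1,\kappa'+2c\}$, and let $D=D(\kappa)$ be as in Lemma~\ref{lem:ladder}. Choose the root $o$ so far from $x_0$ that $x_0\le_{\kappa'}y$ implies $d(o,y)\ge D$.

Given $x_i$, let $z_i\succeq x_i$ be provided by Lemma~\ref{lem:neck}. By extendability, choose $x_{i+1}$ within $K(\ell+1)$ of $z_i$ with $z_i\le_K B(x_{i+1},\ell)$. By Lemma~\ref{lem:ladder}(1),
\begin{equation}\label{eq:nest}
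x_{i+1}\le_\ell w\ \Longrightarrow\ w\in U(z_i)\subset U(x_i).
\end{equation}
In particular the shadows $U(x_i)$ are nested. Since $B(x_{i+1},\ell)\subset U(z_i)\subset U(x_i)$, the sequence $\gamma=(x_i)$ is a $(\kappa,\ell)$-ladder. It has bounded steps, so it is a uniform quasi-geodesic ray by Lemma~\ref{lem:ladder}. Define
\[
t(w)=\max\big(\{0\}\cup\{i: w\in U(x_i)\}\big),\qquad\tau(w)=x_{t(w)}.
\]

\begin{claim}\label{cl:near}
If $d(w,x_j)\le s$, where $s$ is a positive integer, then $|t(w)-j|\le Cs$. In particular $t(w)$ is finite.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl:near}.}
If $j>s$, then $x_{j-s}\le_{\kappa'}w$ by Lemma~\ref{lem:ladder}(2), so $t(w)\ge j-s-1$ by \eqref{eq:nest}. This inequality is trivial if $j\le s$. Conversely, suppose that $w\in U(x_i)$ with $i>j$. Then $x_i\le_{Cs}x_j$ by \eqref{eq:lip}, and also $x_j\le_{\kappa'}x_i$. Hence $d(x_i,x_j)\le Cs$, and so $i-j\le Cs$.\hfill$\blacksquare$

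\begin{claim}\label{cl:far}
If $|t(p)-t(w)|\ge3$, then both $p$ and $w$ are within $C(d(p,w)+1)$ of $\gamma$.
\end{claim}

\noindent\textit{Proof of Claim \ref{cl:far}.}
We may assume that $t(p)\ge t(w)+3$. Let $i=t(w)+2$. Then $w\notin U(x_{i-1})$, so $x_i\not\le_{K_1}w$ by \eqref{eq:nest}. Also $p\in U(x_{i+1})\subset U(z_i)$. By Lemma~\ref{lem:neck} and \eqref{eq:lip},
\[
d(w,z_i)\le d(w,p\wedge w)+L_1+d(z_i\wedge w,z_i\wedge p)+\kappa\le C(d(p,w)+1).
\]
As $d(z_i,x_i)\le L_1$, this proves the claim for $w$, and the claim for $p$ follows.\hfill$\blacksquare$

\smallskip
By Claim~\ref{cl:near}, $\tau$ moves points of $\gamma$ a bounded distance. Let $p$ and $w$ be adjacent. Either $|t(p)-t(w)|\le2$, or both points are near $\gamma$ by Claim~\ref{cl:far}, and then Claim~\ref{cl:near} bounds $|t(p)-t(w)|$. So $\tau$ is coarsely Lipschitz. Claim~\ref{cl:far} also gives the contraction hypothesis of Lemma~\ref{lem:contr}.

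Thus $\gamma$ is Morse, with gauge independent of $x_0$. A limit of geodesics from $x_0$ to $x_i$ is the required geodesic ray.
\end{proof}

\section{Rank rigidity}\label{sec:rr}

Let $X$ be a Cayley graph of the infinite group $G$, with a coarse median $\mu$ of rank at most $\nu$. Let $\Omega$ be the closure of the set of $G$-translates of $\mu$ under pointwise convergence. It is $G$-invariant, and every limit of $(X,\mu')$ with $\mu'\in\Omega$ has the form $(X,\mu'')$ with $\mu''\in\Omega$. If $\mu$ is invariant, then every element of $\Omega$ is at bounded distance from $\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:derham}]
Consider quasi-median quasi-isometries
\[
\Phi\colon X_1\times\dots\times X_k\to(X,\mu'),
\]
where $\mu'\in\Omega$ and the $X_i$ are unbounded extendable coarse median graphs. There is one with $k=1$, by Proposition~\ref{prop:ext}. Such a product contains a quasi-isometrically embedded copy of $[0,\infty)^k$, so an asymptotic cone of $X$ contains a $k$-dimensional cube. Hence $k\le\nu$ by Theorem~\ref{thm:bow}, and we can choose $\Phi$ with $k$ maximal.

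Suppose that some factor, say $X_1$, has a limit $X_1'$ that splits. Then $X_1'\times X_2\times\dots\times X_k$ is a limit of the product along some base points $e_r$. Compose $\Phi$ with the element of $G$ that takes $\Phi(e_r)$ to the identity. A subsequence of these maps converges to a quasi-median quasi-isometry
\[
X_1'\times X_2\times\dots\times X_k\to(X,\mu''),\qquad\mu''\in\Omega.
\]
Splitting $X_1'$ now contradicts the maximality of $k$.

By Theorem~\ref{thm:alt}, every $X_i$ therefore has bounded traces, and Proposition~\ref{prop:morse} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two cases are exclusive. Indeed, an asymptotic cone of a product of two unbounded geodesic spaces is a product of two non-degenerate geodesic spaces, and so has no cut-point. On the other hand, a Morse element produces cut-points.

Take $\Phi$ as in the previous proof. If $k\ge2$, we are in case (2). When $\mu$ is invariant, $\mu'$ is at bounded distance from $\mu$, so $\Phi$ is quasi-median for $\mu$ itself.

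If $k=1$, then $X$ contains an $M$-Morse geodesic ray for some gauge $M$. We produce a Morse element by a pumping argument, as in \cite{CRSZ}. By Theorem~\ref{thm:nav}, $X$ has the Morse local-to-global property. Let $L$ be an integer scale for it, for a gauge common to all subsegments of the ray. In the word labelling the ray, some subword of length $L+2$ occurs at two positions $i<j$ with $j-i\ge L+2$. Let $u$ be the subword from position $i$ to position $j$. Every subpath of length at most $L$ of the periodic path labelled by the powers of $u$ is a translate of a subsegment of the ray. So this path is a Morse quasi-geodesic, and $u$ represents a Morse element.

Finally, suppose that $\mu$ is invariant and $k=1$. By Theorem~\ref{thm:nav}, $X$ has a $G$-invariant undirected navigable path system. The Morse element rules out linear divergence. By Theorem~\ref{thm:dsz}, $G$ is virtually cyclic or acylindrically hyperbolic.
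\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
If $G$ is quasi-isometric to a product of two unbounded geodesic spaces, then none of its asymptotic cones has a cut-point, so it has linear divergence. Linear divergence gives a cone without cut-points, and such a cone rules out Morse rays. If there is no Morse ray, then there is no Morse element, and $G$ is quasi-isometric to a product by Theorem~\ref{thm:main}.
\end{proof}

\section{Examples and applications}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Having a coarse median of finite rank is invariant under quasi-isometry. A finite-dimensional CAT(0) cube complex has one, namely the median of its $1$-skeleton. So does a hierarchically hyperbolic space, by \cite[Theorem 7.3]{BHS}. This covers the first two cases.

Let $G$ act metrically properly and coboundedly on a geodesic median space $Y$. The orbit map is a quasi-isometry, and isometries preserve the median. So it suffices to show that the median of $Y$ is a coarse median of finite rank.

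Choose $s>0$ such that an orbit is $s/2$-dense. Suppose that $Y$ contains a median $n$-cube all of whose edges have length at least $s$. Consider the $n$ points at distance $s$ from one vertex, along geodesics to its neighbours. They are pairwise at distance $2s$, so they give $n$ distinct orbit points within distance $2s$ of a common orbit point. By properness, $n$ is at most some constant $\nu$.

A finite set $A\subset Y$ generates a finite median subalgebra $\Pi_0$, of size bounded in terms of $|A|$. Each wall of $\Pi_0$ has a width, and the distance between two points of $\Pi_0$ is the sum of the widths of the walls that separate them. Let $\Pi$ be the quotient obtained by collapsing all walls of width less than $s$. Pairwise crossing walls of $\Pi_0$ are dual to a cube, so $\Pi$ has rank at most $\nu$. Let $\varphi$ be the quotient map and $\lambda$ any section. Then (C2) holds, with error at most $s$ times the number of walls of $\Pi_0$. Property (C1) holds in every median space.
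\end{proof}

Theorem~\ref{thm:main} can also be used to show that a group is not coarse median. A group that has an asymptotic cone without cut-points, and is not quasi-isometric to a product of two unbounded spaces, has no coarse median of finite rank. In particular it is not quasi-isometric to any finite-dimensional CAT(0) cube complex or hierarchically hyperbolic space. The same holds for an infinite group that has cut-points in some asymptotic cone but contains no Morse element.

\begin{thebibliography}{CRSZ22}

\bibitem[ABD21]{ABD} C.~Abbott, J.~Behrstock and M.~G. Durham, \emph{Largest acylindrical actions and stability in hierarchically hyperbolic groups}, Trans. Amer. Math. Soc. Ser. B \textbf{8} (2021).

\bibitem[AZ26]{AZ} C.~Abbott and S.~Zbinden, \emph{Connections between the topology of the Morse boundary, the Morse local-to-global property and acylindrical hyperbolicity}, arXiv:2605.11126.

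\bibitem[Bal85]{Bal} W.~Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985).

\bibitem[BB08]{BB} W.~Ballmann and S.~Buyalo, \emph{Periodic rank one geodesics in Hadamard spaces}, Contemp. Math. \textbf{469} (2008).

\bibitem[BD14]{BD} J.~Behrstock and C.~Dru\c{t}u, \emph{Divergence, thick groups, and short conjugators}, Illinois J. Math. \textbf{58} (2014).

\bibitem[BHS19]{BHS} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. \textbf{299} (2019).

\bibitem[Bow13]{Bow13} B.~H. Bowditch, \emph{Coarse median spaces and groups}, Pacific J. Math. \textbf{261} (2013).

\bibitem[Bow16]{Bow16} B.~H. Bowditch, \emph{Some properties of median metric spaces}, Groups Geom. Dyn. \textbf{10} (2016).

\bibitem[Bow18a]{Bow18} B.~H. Bowditch, \emph{Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. \textbf{293} (2018).

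\bibitem[Bow18b]{BowH} B.~H. Bowditch, \emph{Convex hulls in coarse median spaces}, preprint (2018).

\bibitem[BM00]{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000).

\bibitem[BS87]{BS} K.~Burns and R.~Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem[CS11]{CS} P.-E. Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[CRSZ22]{CRSZ} M.~Cordes, J.~Russell, D.~Spriano and A.~Zalloum, \emph{Regularity of Morse geodesics and growth of stable subgroups}, J. Topol. \textbf{15} (2022).

\bibitem[DMS10]{DMS} C.~Dru\c{t}u, S.~Mozes and M.~Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem[DSZ26]{DSZ} C.~Dru\c{t}u, D.~Spriano and S.~Zbinden, \emph{Weak rank rigidity for groups with a navigable path system}, arXiv:2605.29837.

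\bibitem[DHS17]{DHS} M.~G. Durham, M.~Hagen and A.~Sisto, \emph{Boundaries and automorphisms of hierarchically hyperbolic spaces}, Geom. Topol. \textbf{21} (2017).

\bibitem[Fio18]{Fio} E.~Fioravanti, \emph{The Tits alternative for finite rank median spaces}, Enseign. Math. \textbf{64} (2018).

\bibitem[GO07]{GO} R.~Geoghegan and P.~Ontaneda, \emph{Boundaries of cocompact proper CAT(0) spaces}, Topology \textbf{46} (2007).

\bibitem[Hae16]{Hae} T.~Haettel, \emph{Higher rank lattices are not coarse median}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[HW41]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[KR21]{KR} C.~Kent and R.~Ricks, \emph{Asymptotic cones and boundaries of CAT(0) spaces}, Indiana Univ. Math. J. \textbf{70} (2021).

\bibitem[KL97]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997).

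\bibitem[Man26]{Man} G.~Mangioni, \emph{A continuum of coarse medians for all mapping class groups and right-angled groups}, arXiv:2610.09162.

\bibitem[MM99]{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[NR98]{NR} G.~Niblo and L.~Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology \textbf{37} (1998).

\bibitem[NWZ19]{NWZ} G.~Niblo, N.~Wright and J.~Zhang, \emph{A four point characterisation for coarse median spaces}, Groups Geom. Dyn. \textbf{13} (2019).

\bibitem[PS23]{PS} H.~Petyt and D.~Spriano, \emph{Unbounded domains in hierarchically hyperbolic groups}, Groups Geom. Dyn. \textbf{17} (2023).

\bibitem[PSZ24]{PSZ} H.~Petyt, D.~Spriano and A.~Zalloum, \emph{Hyperbolic models for CAT(0) spaces}, Adv. Math. \textbf{450} (2024).

\bibitem[RST22]{RST} J.~Russell, D.~Spriano and H.~C. Tran, \emph{The local-to-global property for Morse quasi-geodesics}, Math. Z. \textbf{300} (2022).

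\bibitem[\v{S}W17]{SW} J.~\v{S}pakula and N.~Wright, \emph{Coarse medians and Property A}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Zei16]{Zei} R.~Zeidler, \emph{Coarse median structures and homomorphisms from Kazhdan groups}, Geom. Dedicata \textbf{180} (2016).

\end{thebibliography}

\end{document}
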